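\documentclass[a4paper,11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\EE}{\mathbb{E}}
\newcommand{\LL}{\mathbb{L}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bN}{\mathbf{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf{1}}
\newcommand{\arc}{\mathrm{arc}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\title[Heisenberg ferrimagnets at positive temperature]
{Heisenberg ferrimagnets at positive temperature and the Lee--Yang theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that every periodic, unfrustrated quantum Heisenberg ferrimagnet in dimension $d\geq3$ is spontaneously magnetised at low temperature, and that its magnetisation tends to the Lieb--Mattis value. The spins and the couplings are arbitrary. The proof combines random loops with the Lee--Yang property, and uses neither reflection positivity nor an expansion. For all unfrustrated periodic Heisenberg models it also gives an infrared bound, optimal up to an arbitrarily small power, throughout the ordered phase, and it shows that the magnetisation can jump only where phases with different amounts of long-range order coexist.
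\end{abstract}

\maketitle
\tableofcontents

\section{Introduction and results}

In 1948 N\'eel explained the magnetism of the ferrites by two sublattices which are magnetised in opposite directions, but by different amounts, and he called the phenomenon \emph{ferrimagnetism} \cite{neel}. Its quantum-mechanical basis is a theorem of Lieb and Mattis \cite{LM}. Suppose that the sites of a Heisenberg model are split into two blocks $A$ and $B$, with ferromagnetic couplings inside each block and antiferromagnetic couplings between them. Then the ground state has total spin $|S_A-S_B|$, where $S_A$ and $S_B$ are the maximal spins of the blocks. Long-range order in the ground state follows when $S_A-S_B$ is extensive \cite{tian}.

At positive temperature there is no order in dimensions $d\leq2$ \cite{MW}. For $d\geq3$, Dyson, Lieb and Simon \cite{DLS} proved N\'eel order for antiferromagnets using reflection positivity, but their reflections exchange the two blocks and so require $S_A=S_B$. Mishra and Senthilkumar \cite{MS} have recently allowed small perturbations of the couplings of the spin-$\frac12$ antiferromagnet, at positive temperature when $d\geq4$. The other extreme, $B=\varnothing$, is the ferromagnet. Its low-temperature order was established this year in \cite{OAI}, and Klippel \cite{klippel} adapted the method to the interchange process. That proof starts from the fact that deviations from the fully polarised state are rare at low temperature. In a ferrimagnet such deviations have positive density even in the ground state, which is not explicitly known.

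On the complete graph the two-block model was solved by Bj\"ornberg, Rosengren and Ryan \cite{BRR} using Schur--Weyl duality; it is their \textsc{wb}-model with $r=2$. If a fraction $\rho>\frac12$ of the spins lies in $A$, their formulas give a magnetisation which tends to $2\rho-1$ at low temperature.

In this work we prove the same statement on every periodic lattice of dimension $d\geq3$ (Theorem \ref{thm:ferri}). As far as we know, order at positive temperature had not been proved for any finite-range isotropic quantum ferrimagnet with two non-empty blocks. The central estimate in the proof does not require the temperature to be low. It therefore has two further consequences, which apply equally to ferromagnets and antiferromagnets: an infrared bound in the whole ordered phase (Theorem \ref{thm:IR}), and a continuity theorem for the magnetisation (Theorem \ref{thm:cont}).

\subsection{Ferrimagnetic order}

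Let $\LL$ be a connected graph of finite degree whose vertex set is the product of $\ZZ^d$ with a finite set, and whose edge set is invariant under $\ZZ^d$. The sites with first coordinate $v$ form the \emph{cell} $v$. We fix a partition $\LL=A\cup B$, spins $S_x\in\{\frac12,1,\frac32,\dotsc\}$, and couplings $J_{xy}>0$ on the edges, all invariant under $\ZZ^d$. Let $\eps_x=1$ on $A$ and $\eps_x=-1$ on $B$. On the torus $\LL/L\ZZ^d$ we consider
\begin{equation}\label{eq:H}
H=-2\sum_{\{x,y\}}\eps_x\eps_yJ_{xy}\,\bS_x\cdot\bS_y-h\sum_x\eps_xS^{(3)}_x,\qquad h>0,
\end{equation}
and we write $\langle\cdot\rangle$ for its Gibbs state at inverse temperature $\beta$. With sums running over the cell $v$, put
\[
q=\sum_x2S_x,\quad \rho=\frac1q\sum_{x\in A}2S_x,\quad
M_v=\frac2q\sum_xS_x^{(3)},\quad \bN_v=\frac2q\sum_x\eps_x\bS_x .
\]
The uniform and the staggered magnetisation are $M=\langle M_0\rangle$ and $m=\langle N^{(3)}_0\rangle$.

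By an \emph{equilibrium state} we mean a $\ZZ^d$-invariant state of the infinite system with $h=0$ which minimises the free energy per cell, or the energy per cell if $\beta=\infty$. For $\beta<\infty$ these are the invariant KMS states. Any limit of the states $\langle\cdot\rangle$ along which $L\to\infty$, $h\to0$ and $(\beta,J)$ converges is an equilibrium state for the limiting parameters. We refer to \cite[Section 6.2]{BR} for this theory.

\begin{theorem}\label{thm:ferri}
Let $d\geq3$ and $\rho>\frac12$. For each $\delta>0$ there is $\beta_0<\infty$ with the following property. If $\beta_0\leq\beta<\infty$, then every limit $\psi$ of $\langle\cdot\rangle$, as first $L\to\infty$ and then $h\downarrow0$, is an equilibrium state with
\[
|\psi(M_0)-(2\rho-1)|\leq\delta,\qquad \psi(N_0^{(3)})\geq2\rho-1-\delta .
\]
\end{theorem}

Examples are the cubic lattice with different spins on its two sublattices, and the spin-$\frac12$ antiferromagnet on the cubic lattice with an extra site on each edge. The case $B=\varnothing$ contains the main theorem of \cite{OAI}, with a different proof. Neither hypothesis can be dropped: for $d\leq2$ the Mermin--Wagner theorem applies, and $\rho=\frac12$ includes weakly coupled dimers, which do not order. We argue by compactness and obtain no value for $\beta_0$.

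\subsection{Correlations in the ordered phase}

For the next two results $\rho$ is arbitrary. The \emph{spontaneous magnetisation} $m^\star(\beta,J)$ is the maximum of $|\psi(\bN_0)|$ over all equilibrium states $\psi$. Let $\bar\bN_K$ be the average of $\bN_v$ over $\|v\|_\infty\leq K$. We measure transverse fluctuations by
\begin{equation}\label{eq:chi}
\chi(v)=\frac q2\int_0^\beta\big\langle e^{tH}N^{(1)}_0e^{-tH}N^{(1)}_v\big\rangle\,dt,
\qquad g(K)=\big\langle(\bar N^{(1)}_K)^2\big\rangle .
\end{equation}
The function $\chi$ is even, positive definite and non-negative.

\begin{theorem}\label{thm:IR}
Let $d\geq3$ and $\beta<\infty$, and suppose that $m^\star(\beta,J)>0$. For each $p>2$ there are $C,h_0>0$ such that
\[
\sum_{|v|\leq K}\chi(v)\leq CK^p,\qquad g(K)\leq CK^{p-d}
\]
for all $K\geq1$, $h\leq h_0$ and $L\geq h^{-d}$.
\end{theorem}

Spin-wave theory predicts these bounds with $p=2$, and Bogoliubov's inequality shows that they fail for $p<2$.

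\subsection{Continuity of the magnetisation}

The \emph{long-range order} of an equilibrium state is $\ell(\psi)=\lim_{K}\psi(|\bar\bN_K|^2)^{1/2}$. It depends only on the rotation-invariant correlations $\psi(\bS_x\cdot\bS_y)$. The ergodic components of an equilibrium state are equilibrium states, so $\ell(\psi)\leq m^\star$.

\begin{theorem}\label{thm:cont}
Let $d\geq3$ and $\beta\in(0,\infty]$. Suppose that all equilibrium states at $(\beta,J)$ have the same long-range order. Then $m^\star$ is continuous at $(\beta,J)$, jointly in the temperature and the couplings.
\end{theorem}

In particular, if all invariant ground states have the same positive long-range order, then the order survives at low temperature and under small periodic changes of the couplings. For finite $\beta$ the theorem excludes the behaviour of the Ising chain with inverse-square interaction, whose magnetisation jumps \cite{ACCN} although its invariant Gibbs states are always mixtures of the two ordered ones \cite{raoufi}. We do not exclude first-order transitions, at which the hypothesis of the theorem would fail.

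\subsection{Heuristics and sources of the method}

In the loop representation, the field $h$ places \emph{pins} on the loops, and $\chi$ is the mean occupation time of a loop which is followed until it meets a pin. If this path were a translation-invariant random walk it could not be slower than diffusive, and that is the content of the infrared bound.

We prove that the path becomes such a walk on large scales whenever the transverse long-range order vanishes. There are two reasons. Local rewiring shows that the future of the path is independent of its past, given the local environment. The Lee--Yang property, through Newton's inequality, shows that the mean occupation time in that environment does not fluctuate. Since the infrared bound in turn excludes transverse long-range order, such order cannot grow continuously from zero as $h$ is lowered. In a ferrimagnet all long paths drift in the time direction, and this ties the transverse order to the continuous quantity $2\rho-1-M$, which must therefore stay small.

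Several ingredients are borrowed. Pins, and stability of the generating polynomial of next pins, are used in \cite{OAI}. Our Lemma \ref{lem:stable} is a variant of this, proved by the contraction method of Asano \cite{asano} in the form developed in \cite{COSW,BBL}. Gaussian bounds from Lee--Yang zeros go back to Newman \cite{newman}. The rewiring arguments are in the spirit of the indistinguishability theorem of Lyons and Schramm \cite{LS}, which El Alami, Pete and Tim\'ar extended to the interchange process (see \cite[Lemma 5.4]{klippel}). We also use the Burton--Keane argument \cite{BK} and the entropy criterion for the Liouville property \cite{BC,BDKY}.

\section{Loops, pins and stable polynomials}

From now on $h\leq1$. Constants $c,C$ may depend on $\LL$, the spins, a lower bound for $\beta$, and positive upper and lower bounds for $J$.

\subsection{The loop representation}

We recall the representation of T\'oth \cite{toth} and Aizenman and Nachtergaele \cite{AN}, with higher spins treated as in \cite{nachtergaele}. Replace each site $x$ by $2S_x$ \emph{lines}, which inherit $\eps$, $J$ and adjacency from their sites. The graph of lines is connected. Labelling the lines of a cell by $\ZZ_q$, we get the space-time
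\[
X=(\ZZ/L\ZZ)^d\times\ZZ_q\times(\RR/\beta\ZZ),
\]
equipped with its length measure. For a set $E$ of cells, $X_E$ is the part of $X$ over $E$.

A configuration consists of a Poisson process of \emph{links}, with rate $J_{xy}$ for each pair of adjacent lines, a Poisson process of \emph{pins} with rate $h$ on $X$, and a uniform permutation of the lines of each site at time $0$, which we call the \emph{seam}. Starting from $x\in X$, move along the line at unit speed in the time direction $\eps$. Jump across every link that is met, and continue in the direction belonging to the new line. This defines a flow $x\mapsto x_s$ which preserves length, and whose orbits are the \emph{loops}. A loop is \emph{free} if it has no pin. We let $\PP$ be the law of the configuration weighted by $2$ to the number of free loops. Summing over the pins gives each loop $\gamma$ its usual weight $1+e^{-h|\gamma|}$.

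The pins cut the other loops into \emph{arcs}. A \emph{strand} is an arc or a free loop. The \emph{future} of $x$ runs from $x$ to the next pin, or once around if the loop is free, and its \emph{past} is defined likewise. Below, $f$ is a non-negative function on $X$ which is piecewise constant in time. We write $b_f(x)$ for its integral over the future of $x$, and $f(\alpha)$ for its value at the final pin of the arc $\alpha$. Let $w=1$ on arcs and $w=\frac12$ on free loops.

A \emph{box} $\Lambda=\Lambda_K$ consists of all points at one time over a cube of cells of radius $K$. Let $r_\gamma$ be the fraction of $\Lambda$ which lies on the strand $\gamma$. The letter $\alpha$ always denotes an arc.

After the spins in $B$ are rotated by $\pi$ about the second axis, arcs carry spin up, free loops carry independent uniform spins, and a transverse operator reverses the spin along its loop. This gives the standard identities
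\begin{gather}
m=\EE[\one_\arc(x)],\qquad M=\EE[\eps_x\one_\arc(x)],\qquad
\chi(v)=\EE[w(x)\,b_{\one_{X_{\{v\}}}}(x)],\label{eq:dict1}\\
g(K)=\EE\sum_\gamma r_\gamma^2,\qquad
\big\langle(\bar N_K^{(3)})^2\big\rangle
=\EE\Big[\Big(\sum_\alpha r_\alpha\Big)^2+\sum_{\gamma\text{ free}}r_\gamma^2\Big],\label{eq:dict2}
\end{gather}
where $x$ lies on a uniformly chosen line of the cell $0$, at any fixed time.

Adding a link multiplies the weight of a configuration by $\frac12$, $1$ or $2$, and adding a pin at $y$ multiplies it by $w(y)$. In particular, links and pins have densities at most $2J$ and $h$. Mecke's formula for the pins reads
\begin{equation}\label{eq:mecke}
\EE\sum_{\text{pins }y}\Psi(\omega,y)=h\int_X\EE\big[w(y)\Psi(\omega+y,y)\big]\,dy .
\end{equation}
It gives
\begin{equation}\label{eq:Gf}
\EE\sum_\alpha r_\alpha f(\alpha)=hG_f,\qquad\text{where }
G_f=\frac1{|\Lambda|}\sum_{x\in\Lambda}\EE[w(x)b_f(x)] .
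\end{equation}
For $f=1$ this is the Ward identity $h\sum_v\chi(v)=m$.

We will often modify configurations as follows. Let $Z$ be a finite connected set of lines. The \emph{window} $Z\times(t-\eta,t+\eta)$ is \emph{empty} if it meets no link, pin or seam. Removing an empty window cuts the strands through it into \emph{pieces}.

\begin{lemma}[Rewiring]\label{lem:rewire}
Let $z_0,\dotsc,z_k$ be a simple path in $Z$. If the window is empty, one can insert $k$ random links in it so that the strand entering along $z_0$ leaves along $z_k$, and for $i\geq1$ the strand entering along $z_i$ leaves along $z_{i-1}$. The new configuration $\omega'$ satisfies
\[
\EE[\Psi(\omega');\text{ the window is empty}]\leq C_{k,\eta}\,\EE[\Psi(\omega)]\qquad\text{for all }\Psi\geq0 .
\]
\end{lemma}

In particular, any piece which ends at the window can be joined to any piece which begins there.

\begin{proof}
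Link $z_{i-1}$ to $z_i$ at time $t_i$. Choose the times uniformly in the window, subject to $t_{i+1}$ being ahead of $t_i$ in the direction of $z_i$. The strands are then connected as stated. The allowed times have volume at least $(2\eta)^k/k!$, the weight changes by a factor at least $2^{-k}$, and $\omega$ is recovered from $\omega'$ by emptying the window. The bound follows from Mecke's formula for the links.
\end{proof}

\subsection{Consequences of the Lee--Yang property}

The following lemma is proved in Appendix \ref{app:stable}. It is where the value $2$ of the loop weight matters.

\begin{lemma}\label{lem:stable}
For $f_1,f_2\geq0$, the polynomial
\[
P(z_1,z_2)=\EE\prod_\alpha\big(1+r_\alpha(z_1f_1(\alpha)+z_2f_2(\alpha))\big)
\]
has no zeros with $\operatorname{Im}z_1>0$ and $\operatorname{Im}z_2>0$.
\end{lemma}

Write $\bar b_f(\alpha)=|\Lambda|^{-1}\sum_{x\in\Lambda\cap\alpha}b_f(x)$. Sums over $\alpha\neq\alpha'$ are over ordered pairs.

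\begin{lemma}\label{lem:newton}
We have
\begin{gather}
\EE\sum_{\alpha\neq\alpha'}\bar b_f(\alpha)\bar b_f(\alpha')\leq G_f^2,\label{eq:newton}\\
\EE\sum_{\alpha\neq\alpha'}r_\alpha f_1(\alpha)\bar b_{f_2}(\alpha')\leq2hG_{f_1}G_{f_2},\label{eq:newton2}\\
\operatorname{Var}\sum_\alpha r_\alpha\leq g(K),\qquad
m^2+2g(K)\leq\big\langle|\bar\bN_K|^2\big\rangle\leq m^2+3g(K).\label{eq:var}
\end{gather}
\end{lemma}

\begin{proof}
With $f_1=f$ and $f_2=0$ we get a real polynomial $1+c_1z+c_2z^2+\dotsb$ with only real zeros. Newton's inequality $2c_2\leq c_1^2$ says that
\begin{equation}\label{eq:newton0}
\EE\sum_{\alpha\neq\alpha'}r_\alpha f(\alpha)\,r_{\alpha'}f(\alpha')\leq(hG_f)^2 .
\end{equation}
Apply \eqref{eq:mecke} to the final pin of $\alpha'$, and keep only the terms in which the new pin falls on an arc other than $\alpha$. This replaces $r_{\alpha'}f(\alpha')$ by $h\bar b_f(\alpha')$ and can only decrease the left side. Doing the same for $\alpha$ gives \eqref{eq:newton}. For \eqref{eq:newton2}, take $f=\lambda f_1+f_2/\lambda$ in \eqref{eq:newton0}, keep the cross terms, optimise $\lambda$, and make one replacement. Finally, \eqref{eq:var} follows from \eqref{eq:newton0} with $f=1$ and from \eqref{eq:dict2}, since the two transverse components contribute equally.
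\end{proof}

The next lemma says that a strand with a large occupation time still has ordinary arcs near it.

\begin{lemma}\label{lem:tilt}
Let $\mathcal B$ be the event that no point of $\Lambda$ lies on an arc and has $b_f\leq s$. Then
\[
\frac1{|\Lambda|}\sum_{x\in\Lambda}\EE[b_f(x);\mathcal B]\leq CG_f\Big(\frac{\sqrt{g(K)}}{m^2}+\frac{G_f}{ms}\Big).
\]
\end{lemma}

\begin{proof}
Write $g=g(K)$. Let $\mu$ be the law of a configuration with a distinguished arc $\alpha$, weighted by $r_\alpha f(\alpha)/(hG_f)$, and let $r'=\sum_{\alpha'\neq\alpha}r_{\alpha'}$. Take $f_1=1$ and $f_2=f$ in Lemma \ref{lem:stable}. Then $P(z,0)=\prod_j(1+\kappa_jz)$ with $\kappa_j>0$, and
\[
\sum_j\kappa_j=m,\qquad\sum_j\kappa_j^2=m^2-\EE\sum_{\alpha\neq\alpha'}r_\alpha r_{\alpha'}\leq g .
\]
The real rational function $\partial_2P(z,0)/P(z,0)$ vanishes at infinity and has non-positive imaginary part in the upper half-plane. It is therefore a non-negative combination of the functions $1/(1+\kappa_jz)$. Hence
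\[
\EE_\mu\prod_{\alpha'\neq\alpha}(1+r_{\alpha'}z)=\frac{\partial_2P(z,0)}{\partial_2P(0,0)}
\]
is a convex combination of the polynomials $P(z,0)/(1+\kappa_jz)$. Its coefficients of $z$ and $z^2$ give
\[
\EE_\mu r'\geq m-\sqrt g,\qquad\EE_\mu(r')^2\leq m^2+\EE_\mu\sum_{\alpha'\neq\alpha}r_{\alpha'}^2 .
\]
In \eqref{eq:newton2} take $f_1=f$, and let $f_2$ equal $1/(\eta|\Lambda|)$ on the segments of length $\eta$ just ahead of the points of $\Lambda$, and $0$ elsewhere. In the limit $\eta\to0$ we have $\bar b_{f_2}(\alpha')\geq r_{\alpha'}^2/2$ and $G_{f_2}\leq g$, so the last expectation is at most $4g$. Chebyshev's inequality now gives $\mu(r'<m/2)\leq C\sqrt g/m^2$.

Again by \eqref{eq:newton2}, $\EE_\mu\sum_{\alpha'\neq\alpha}\bar b_f(\alpha')\leq2G_f$. So outside an event of $\mu$-probability at most $C\sqrt g/m^2+4G_f/(ms)$, some point of $\Lambda$ on an arc $\alpha'\neq\alpha$ has $b_f\leq s$. If we erase the final pin of $\alpha$, this point remains on an arc and keeps its future. The lemma follows by applying \eqref{eq:mecke} to that pin, since $w\geq\frac12$.
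\end{proof}

\subsection{Uniform integrability of occupation times}

Ellipsoids in $\RR^d$ are always centred at the origin. We identify an ellipsoid $E$ with the set of cells in it, write $|E|$ for its volume, and put $\chi(E)=\sum_{v\in E}\chi(v)$. Here $\chi$ is set to zero outside $(-L/2,L/2]^d$. If $E$ contains the unit ball, its number of cells is comparable to $|E|$.

\begin{proposition}\label{prop:UI}
There is $C$ such that, for all $K\geq1$ and $m_0,\zeta>0$, the following holds with some $\lambda<\infty$. Suppose that $m\geq m_0$, that the ellipsoid $E$ contains the ball of radius $CK$, that $4E\subset(-L/2,L/2)^d$, and that $U\geq\max(1,\chi(4E))$. Let $b(x)$ be the time spent in $X_E$ by the future of $x$. Then, for $x$ uniform in $X_E$,
\[
\EE[b(x);\,b(x)>\lambda U]\leq\big(Cm^{-2}\sqrt{g(K)}+\zeta\big)U .
\]
\end{proposition}

\begin{proof}
Let $a(x)$ be the time spent in $X_E$ by the past of $x$, and $\tau_\gamma$ the time spent there by the strand $\gamma$. Define $a^+$, $b^+$ and $\tau^+$ in the same way for $2E$. By \eqref{eq:dict1}, $\EE b^+(x)\leq CU$ on $X_{2E}$. Integration along each strand gives
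\begin{equation}\label{eq:UI1}
\int_{X_E}b\,\one\{b>\lambda U\}\leq\sum_\gamma\tau_\gamma^2\,\one\{\tau_\gamma>\lambda U\}
\leq6\int_{X_E}(a\wedge b)\,\one\{a\wedge b>\lambda U/4\}.
\end{equation}
For $x\in X_E$ choose uniformly a box $\Lambda$ of radius $K$ containing $x$. Its lines belong to a connected set $Z$ of diameter at most $CK$, and we may assume that $Z$ and the lines adjacent to it lie over $2E$. Call $x$ \emph{good} if the window of half-width $\eta$ over $Z$, at the time of $x$, is empty, and some point of $\Lambda$ lies on an arc and has $b^+\leq\sigma U$.

Adding a pin does not increase $b(x)$. After adding a link, $b(x)$ is at most the sum of the old values of $b$ at $x$ and at the two ends of the link. By Mecke's formula, the points with a non-empty window therefore contribute at most $C_K\eta U|X_E|$ to the mean of the right side of \eqref{eq:UI1}. By Lemma \ref{lem:tilt} with $f=\one_{X_{2E}}$, the other points which are not good contribute at most
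\[
C\big(m^{-2}\sqrt{g(K)}+(m\sigma)^{-1}\big)U|X_E| .
\]

Now let $x$ be good with $a(x)>\lambda U/4$, where $\lambda$ is large compared with $|Z|$. One of the pieces which end at the window spends time at least $a(x)/(2|Z|)$ in $X_E$. There is also a piece which runs from the window to a pin and spends time at most $\sigma U$ in $X_{2E}$. Join them by rewiring. The point where the new arc leaves the window has $a^+\geq a(x)/(2|Z|)$ and $b^+\leq\sigma U$. With $\lambda'=\lambda/(8|Z|)$, Lemma \ref{lem:rewire} bounds the contribution of the good points by $C_{K,\eta}$ times
\begin{align*}
\EE\int_{X_{2E}}a^+\one_\arc\one\{a^+>\lambda'U,\ b^+\leq\sigma U\}
&\leq\sigma U\,\EE\sum_\alpha\tau^+_\alpha\one\{\tau^+_\alpha>\lambda'U\}\\
&\leq\frac\sigma{\lambda'}\,\EE\sum_\alpha(\tau_\alpha^+)^2\leq\frac{C\sigma}{\lambda'}U|X_E| .
\end{align*}
It remains to choose $\eta$ small, $\sigma$ large, and then $\lambda$ large.
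\end{proof}

\section{The local limit}\label{sec:local}

Fix a non-principal ultrafilter on the natural numbers; all limits in $n$ are taken along it. A sequence of parameters $(\beta_n,J_n,h_n,L_n)$ is \emph{admissible} if the $\beta_n$ are finite and bounded away from $0$, the $J_n$ are bounded away from $0$ and $\infty$, and
\[
h_n\to0,\qquad L_n\geq h_n^{-d},\qquad m:=\lim_nm_n>0 .
\]
It is \emph{thin} if moreover $\lim_{K}\lim_ng_n(K)=0$. In this section we describe the loops near a typical point for such sequences.

\subsection{Threads and exchanges}

We add to the configuration an independent Poisson process of \emph{idle} links, with the same rates $J$, which the loops ignore. We also choose a \emph{root} $x$, uniformly in $X$ or in $X_{D_n}$, where $D_n$ are ellipsoids whose shortest axes tend to infinity.

We work on the ultraproduct of these probability spaces with its Loeb measure \cite{loeb}, again denoted by $\PP$. It is used through the following standard facts. A sequence of random variables, called an \emph{observable}, has a limit which is a random variable on the ultraproduct, and the expectations converge if the sequence is uniformly integrable. A sequence of maps which sends $\PP_n$ to at most $C\PP_n+o(1)$ induces a map under which null sets have null preimages, and which preserves the measure if $C=1$.

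The group $\ZZ^d\times\ZZ_q\times\QQ$ acts by \emph{shifts} of the root, which preserve $\PP$. So does the flow for a bounded time, since in such a time it crosses a bounded mean number of links. The shifts of $x$ which do not change its time form its \emph{slice}. We let $\cI$ be the $\sigma$-field of events invariant under these shifts, and we centre boxes at $x$. Any almost sure statement holds at all shifts of the root simultaneously. By Lemma \ref{lem:rewire} it also holds after finitely many rewirings, since countably many paths and windows suffice.

Consider the points whose distance from the root stays bounded. Almost surely, each bounded region contains no pins and finitely many links, at distinct limiting times. Two of these points are on the same \emph{thread} if the flow takes one to the other in a bounded time. There are countably many threads, and each contains a shift of the root. A thread is \emph{short} if it is a loop of bounded length, which is then free. Otherwise it is doubly infinite and we call it \emph{long}. Each thread lies in one strand, but a strand may a priori contain many threads. A point on a long thread $i$ divides it into an earlier half $i^-$ and a later half $i^+$.

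For a bounded observable $F$, the ergodic theorem for the time-one map shows that
\begin{equation}\label{eq:birkhoff}
\bar F(x):=\lim_{T\to\infty}\frac1T\int_0^TF(x_s)\,ds=\lim_{T\to\infty}\frac1T\int_{-T}^0F(x_s)\,ds\qquad\text{a.s.}
\end{equation}
Integrals along the flow are always formed before the limit in $n$. If $Y$ is integrable and constant on threads, then $\EE[FY]=\EE[\bar FY]$.

Two different long threads are \emph{neighbours} if they are joined by a path in the slice whose interior points lie on short threads. Since $\LL$ is connected, any two long threads meeting the slice are joined by a chain of neighbours. Rewiring along the path between neighbours $i$ and $j$ replaces them by two threads which are, up to bounded portions,
\begin{equation}\label{eq:exchange}
k=i^-j^+\qquad\text{and}\qquad k'=j^-i^+ .
\end{equation}
No other long thread is changed. We call this an \emph{exchange}. Applying \eqref{eq:birkhoff} to $k$, we obtain the following.

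\begin{lemma}\label{lem:common}
Suppose that exchanges almost surely do not change the averages of $F$ along $i^-$ and $j^+$. Then $\bar F$ takes the same value on all long threads meeting the slice, and this value is $\cI$-measurable.
\end{lemma}

\subsection{Strands in a thin sequence}

Say that $y\in X$ is \emph{paired} with $y^*$ if these points lie on the two lines entering a link, active or idle, at the same distance $u\leq1$ before it, and no other link, pin or seam lies between either point and the link. The map $y\mapsto y^*$ is an involution which preserves length.

Fix a finite set $W$ of shifts. For a set $\Sigma$, let $\nu(y,\Sigma)$ be the number of points of $y+W$ in $\Sigma$, plus one if $y$ is paired and $y^*\in\Sigma$. Consider the averages of $\nu(y_s,\Sigma)$ over $s\in[0,T]$ and over $s\in[-T,0]$, where $y$ is on a long thread $i$. If $\Sigma$ is a thread, they are defined by exhausting $\Sigma$ with bounded portions; unions and differences are treated additively. We call $\Sigma$ \emph{balanced} for $i$ if the difference of the two averages tends to $0$ as $T\to\infty$. If they have a common limit $\phi(i,\Sigma)$, we say that $i$ \emph{sees} $\Sigma$ with this frequency. The following hold almost surely, for every $W$.

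\begin{enumerate}
\item[(F1)] The frequency $\phi(i,\Sigma)$ exists whenever $\Sigma$ is a thread or a strand. This is the ergodic theorem on the $\sigma$-finite space of rooted configurations with a distinguished $\Sigma$, with counting measure in $\Sigma$. It applies because $\sum_\Sigma\nu(y,\Sigma)\leq|W|+1$, and it also gives convergence in $L^2$ of that space.
\item[(F2)] The average along $i^-$ for $\Sigma=i^+$ tends to zero, and vice versa. Indeed, the mean number of points counted by $\nu$ which are on the same thread, at flow distance more than $R$, tends to zero as $R\to\infty$.
\item[(F3)] If $i$ lies on an arc, then the part of this arc after $i$ is balanced for $i$. This is the ergodic theorem again, since that set is the same for all points of $i$.
\end{enumerate}

\begin{proposition}\label{prop:thin}
For a thin sequence, the following hold almost surely. For every long thread $i$ and every arc $\alpha$ we have $\phi(i,\alpha\setminus i)=0$. No arc contains two threads, and every long thread lies on an arc.
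\end{proposition}

\begin{proof}
Write $\phi(z,\cdot)$ for the frequency along the thread of $z$, or $0$ if that thread is short. We first claim that
\begin{equation}\label{eq:density}
\sup_{\text{strands }\gamma}\ \frac1{|\Lambda_K|}\sum_{z\in\Lambda_K}\phi(z,\gamma)\to0\quad\text{in probability as }K\to\infty .
\end{equation}
By the $L^2$ convergence in (F1), we may replace $\phi$ by the average over a fixed time $T$, with a small error uniformly in $K$. We may also discard the points $z$ which move further than a large constant $R$ in this time. What remains is at most $C_{T,R,W}|\Lambda_K|^{-1}$ times the length of $\gamma$ in a region consisting of a cube of radius $K+R'$ and a bounded time interval, where $R'$ does not depend on $K$. By \eqref{eq:dict2} and the Cauchy--Schwarz inequality, the sum over $\gamma$ of the squares of these quantities has mean at most a constant times $\lim_ng_n(K+R')$. This proves \eqref{eq:density}.

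By \eqref{eq:var} the arcs fill a fraction $m+o(1)$ of $\Lambda_K$, while each strand fills a vanishing fraction. So the slice meets infinitely many arcs, and \eqref{eq:density} implies:
\begin{enumerate}
\item[$(*)$] No union of two strands is seen with frequency bounded below by all but two of the long threads meeting the slice.
\end{enumerate}

\emph{Step 1: $\phi(i,l)=0$ for distinct long threads $i$ and $l$.} Consider the exchange \eqref{eq:exchange} of two neighbours $i,j$. For a thread $l\neq i,j$, property (F1) for $k$ and $l$ gives $\phi(i,l)=\phi(j,l)$. By (F2) before and after the exchange, $i^-$ sees neither $i^+$ nor $j^+$, and $j^+$ sees neither $i^-$ nor $j^-$. Hence $\phi(i,j)=\phi(k,k')=\phi(j,i)$.

Now suppose that $\phi(i,l)=\eta>0$, where we may assume that $i$ meets the slice. If $l$ does not meet the slice, then every long thread of the slice sees $l$ with frequency $\eta$. Otherwise, following a chain from $i$ to $l$, we find a neighbour $i'$ of $l$ with $\phi(i',l)=\phi(l,i')=\eta$. Every other long thread of the slice is joined to one of $i',l$ by a chain which avoids the other, and so sees that other thread with frequency $\eta$. Both cases contradict $(*)$.

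\emph{Step 2: if $i$ is a long thread and $l$ is a thread on an arc, then the part of that arc after $l$ is balanced for $i$.} For $l=i$ this is (F3). Let $l\neq i$ and fix an integer $k_0$. If $K$ is large, the points of $l$ whose box of radius $K$ meets at least $k_0$ arcs have positive frequency along $l$. By Step 1, for a large $W$, the points of $l$ near which $i$ passes have frequency zero. So there is an empty window over a connected set which meets $l$ and at least $k_0$ arcs, and which avoids $i$.

Rewiring in this window does not affect $i$. A piece with both ends at the window can be closed into a free loop, so it is balanced for $i$ by (F1). A piece from a pin to the window can be joined to any \emph{final} piece, from the window to a pin, to form an arc. Their union is therefore balanced too. It follows that the difference between the two averages is the same for all final pieces, up to $o(1)$ as $T\to\infty$. As there are at least $k_0$ of them, and they are disjoint, this difference is at most $2(|W|+1)/k_0+o(1)$ in absolute value. The part of the arc after $l$ consists of one final piece and some pieces of the first kind, up to bounded portions and a half of $l$, which $i$ does not see. Since $k_0$ is arbitrary, the claim follows.

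\emph{Step 3: conclusion.} Let $\alpha$ be an arc and let $i,j$ be neighbours. The set $\alpha\setminus(i\cup j)$ consists of at most three stretches. After the exchange, each of them is either a stretch of an arc, bounded by pins or threads, or a free loop with one thread removed. By Step 2 and (F1), it is balanced for $k=i^-j^+$. Together with Step 1 this gives $\phi(i,\alpha\setminus i)=\phi(j,\alpha\setminus j)$. Thus this frequency is the same for all long threads of the slice, and by $(*)$ it is zero.

In particular, the mean number of points of $x+W$ which are on the arc of $x$ but not on its thread is zero. As $W$ is arbitrary, no arc contains two threads. Finally, if a long thread of a free loop met the slice, then some such thread would have a neighbour on an arc. Their exchange would produce an arc containing two threads.
\end{proof}

\subsection{Loss of memory}

A \emph{future observable} vanishes on free loops. On an arc it is a function of the path from the point to the next pin, and its limit is unchanged if a bounded initial portion of that path is modified. \emph{Past observables} are defined symmetrically. Both kinds are constant on threads.

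The next two propositions say that, in a thin sequence, the future of a point forgets both its past and its precise position.

\begin{proposition}\label{prop:markov}
Consider a thin sequence. Let $a$ be a bounded past observable, and let $b$ be an integrable future observable with $\EE[b\mid\cI]=0$. Then $\EE[ab]=0$.
\end{proposition}

\begin{proof}
Let $\pi(y)$ be the indicator that $y$ is paired and that $y$ and $y^*$ lie on different arcs. Put $F(y)=\pi(y)a(y^*)$. Far out on $i^-$, an exchange of $i$ and $j$ changes $\pi(y)$ or $F(y)$ only if $y^*$ lies on $i^+$ or on the arc of $j$. This has frequency zero by (F2) and Proposition \ref{prop:thin}, and the same holds along $j^+$. By Lemma \ref{lem:common}, $\bar\pi$ and $\bar F$ agree on arcs with $\cI$-measurable functions.

Moreover $\bar\pi>0$ on arcs. Indeed, every long thread $i$ of the slice has a neighbour, and after the exchange the arcs of $k$ and $k'$ both enter the last inserted link. So $\pi=1$ on an interval of $k$. Almost surely, a thread containing such an interval has $\bar\pi>0$, and $\bar\pi$ is the same on $k$ as it was on $i$.

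Suppose that $\pi(x)=1$, and switch the link ahead of $x$ from active to idle or conversely. This exchanges the futures of $x$ and $x^*$, preserves their pasts, and neither creates nor destroys a free loop. It is therefore a measure-preserving involution of the event $\{\pi(x)=1\}$. As for an exchange, it preserves the averages of $\pi$ along half-threads. Hence it preserves $\bar\pi(x)$, and $\bar\pi(x)=\bar\pi(x^*)$. Let $\vartheta=1/\max(\bar\pi,\eta)$. Using first the switch and then the map $x\mapsto x^*$, we get
\begin{align*}
\EE[ab\,\vartheta\bar\pi]=\EE[a(x)b(x)\vartheta\pi]
&=\EE[a(x)b(x^*)\vartheta\pi]\\
&=\EE[a(x^*)b(x)\vartheta\pi]=\EE[b\,\vartheta\bar F]=0 .
\end{align*}
Now let $\eta\to0$.
\end{proof}

\begin{proposition}\label{prop:liouville}
Consider a thin sequence. Let $b(y)\in[0,1]$ be a future observable of $y$, which may also depend on the cell of the root. If $|\Lambda_K|^{-1}\sum_{y\in\Lambda_K}\EE b(y)\to0$ as $K\to\infty$, then $b(x)=0$ almost surely.
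\end{proposition}

\begin{proof}
The links and the seam near the root converge to an ordinary stationary marked point process, whose infinite loops are the long threads. Call a link, active or idle, \emph{inner} if both threads entering it are long. The inner links and the portions of long threads between them form a directed graph. By Poincar\'e recurrence, each vertex has two incoming and two outgoing edges of finite length. A long thread without inner links is regarded as a component by itself.

Let $\cG$ be generated by the limiting point process, with the states of the inner links forgotten, together with the union of the long threads. Put $u=\EE[b\mid\cG]$, which is constant on each edge. If two different threads enter an inner link, they lie on different arcs. Switching the link then preserves $\PP$, the information in $\cG$, and the values of $b$ on the outgoing edges, and it exchanges the values on the incoming edges. If the same thread enters twice, all four values agree. Hence the value of $u$ on an incoming edge is the mean of its values on the two outgoing edges. That is, $u$ is harmonic for the walk $(Y_k)$ which follows a uniformly chosen outgoing edge.

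Start this walk at a typical inner link, in the sense of Palm measure. The environment seen from it is stationary, because in- and out-degrees are equal. A step has finite mean displacement, because the edges are disjoint and the links have finite density. The mean entropy $\mathsf H_k$ of $Y_k$ given the environment is therefore $O(\log k)$. By stationarity, the mean mutual information of $Y_1$ and $Y_k$ is $\mathsf H_k-\mathsf H_{k-1}$, which tends to zero along a subsequence. By Pinsker's inequality, bounded harmonic functions do not change in the first step. So $u$ is constant on each component.

At most two components meet the slice. Otherwise finitely many exchanges would join three of them into a component with at least three ends, and the Burton--Keane argument shows that a stationary graph in $\ZZ^d\times\RR$ or $\ZZ^d\times(\RR/\beta\ZZ)$ has no such component. In any box, therefore, the components which fill less than a fraction $\eta$ cover at most a fraction $2\eta$. It follows that, outside an event of probability $2\eta$, either $x$ is on a short thread or its component fills at least a fraction $2^{-d}\eta$ of $\Lambda_{2K}$. Hence
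\[
2^{-d}\eta\,\big(\EE u(x)-2\eta\big)\leq\frac1{|\Lambda_{2K}|}\sum_{y\in\Lambda_{2K}}\EE u(y).
\]
Letting $K\to\infty$ and then $\eta\to0$ gives $\EE b(x)=\EE u(x)=0$.
\end{proof}

\section{The infrared bound for thin sequences}

Let $d\geq3$ and fix $\theta\in(2/d,1)$. This choice is our only use of the dimension. Define
\[
I=\sup_E\frac{\chi(E)}{|E|^\theta},
\]
where the supremum is over ellipsoids containing the unit ball.

\begin{theorem}\label{thm:equiv}
An admissible sequence is thin if and only if $\lim_nI_n<\infty$.
\end{theorem}

One direction is standard. The Falk--Bruch inequality \cite[Section 3]{DLS} implies that
\[
\langle O^2\rangle\leq\beta^{-1}\chi_O+\tfrac12\sqrt{\chi_O\,\langle[O,[H,O]]\rangle},
\qquad\chi_O=\int_0^\beta\langle e^{tH}Oe^{-tH}O\rangle\,dt,
\]
for self-adjoint $O$. For $O=\bar N_K^{(1)}$ we have $\chi_O\leq CIK^{d\theta-d}$, and the double commutator is at most $CK^{-d}$. Thus
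\begin{equation}\label{eq:FB}
g(K)\leq C(1+I)K^{d\theta-d}.
\end{equation}

For the converse, suppose that the sequence is thin and that $I_n\to\infty$. Choose ellipsoids $E_n$ which attain at least half of the supremum, and let $U_n=\chi_n(E_n)$. Then $U_n\to\infty$, and
\begin{equation}\label{eq:max}
\chi_n(E)\leq2U_n\big(|E|/|E_n|\big)^\theta
\end{equation}
for all ellipsoids $E$ containing the unit ball. The Ward identity gives $U_n\leq1/h_n$. Hence $E_n$ has diameter at most $C|E_n|\leq Ch_n^{-d/2}=o(L_n)$, and its fixed multiples do not feel the size of the torus. We obtain a contradiction in each of two cases.

\subsection{The shortest axis of $E_n$ stays bounded}

By \eqref{eq:max}, the function $\sigma(\lambda)=\lim_n\chi_n(\lambda E_n)/U_n$ lies between $1$ and $2\lambda^{d\theta}$ for $\lambda\geq1$. So $\sigma(8\lambda)\leq8^d\sigma(\lambda)$ for some arbitrarily large $\lambda$. For such $\lambda$, apply Proposition \ref{prop:UI} with $E=2\lambda E_n$, with $U=\chi_n(8\lambda E_n)$, and with $K$ of order $\lambda$. The mean of the occupation time appearing there is at least $c\chi_n(\lambda E_n)\geq c'U$, where $c'$ does not depend on $\lambda$. We fix $\lambda$ so large that the proposition bounds the contribution of its large values by $c'U/2$. The limit of the occupation time divided by $U_n$ is then positive with positive probability.

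Now let the root $x$ be uniform in $X$, and let $v$ be its cell. Let $b(y)$ be the minimum of $1$ and $U_n^{-1}$ times the time spent over $v+4\lambda E_n$ by the future of $y$. This vanishes on short threads, so by Proposition \ref{prop:thin} it is a future observable. By translation invariance and the previous paragraph, $\EE b(x)>0$.

Let $a_1,\dotsc,a_d\geq1$ be the semi-axes of $E_n$, and put $\kappa=\prod_i\max(1,K/a_i)$. The translates of $4\lambda E_n$ by the vectors with $\|\cdot\|_\infty\leq K$ cover each cell at most $C_\lambda K^d/\kappa$ times, and they lie in an ellipsoid of volume at most $C_\lambda\kappa|E_n|$. By \eqref{eq:max},
\[
\frac1{|\Lambda_K|}\sum_{y\in\Lambda_K}\EE b(y)\leq C_\lambda\lim_n\kappa^{\theta-1}.
\]
Since one of the $a_i$ stays bounded, this tends to zero as $K\to\infty$. That contradicts Proposition \ref{prop:liouville}.

\subsection{All axes of $E_n$ diverge}

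Let $\Phi_n$ be a linear map taking $E_n$ to the unit ball. By \eqref{eq:max}, the measures $U_n^{-1}\sum_v\chi_n(v)\delta_{\Phi_nv}$ converge vaguely to a measure $\Gamma$ on $\RR^d$. It is non-zero, even and positive definite, and
\begin{equation}\label{eq:Gamma}
\Gamma(E)\leq C|E|^\theta\qquad\text{for all ellipsoids }E,\text{ however small.}
\end{equation}
Let $D$ be an open ball about the origin, with normalised Lebesgue measure. Let $\Gamma_Df=\one_D(\Gamma*f)$. This is a bounded positive semidefinite operator on $L^2(D)$, whose inner product we write as $(\cdot,\cdot)$.

\begin{lemma}\label{lem:resolvent}
For every $\kappa>0$, the operator $\Pi=\Gamma_D(\kappa+\Gamma_D)^{-1}$ preserves positivity and satisfies $\Pi1\leq1$.
\end{lemma}

\begin{proof}
Let the root be uniform over $D_n=\Phi_n^{-1}D$, and let $\xi\in D$ be the limit of its rescaled cell. It is uniformly distributed and $\cI$-measurable. We regard functions on $D$ as functions on $X$ by means of $\Phi_n$. Fix $f\geq0$ in $C_c(D)$ and let $b=\one_\arc b_f/U_n$.

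By Proposition \ref{prop:UI}, in which $K$ may now be taken arbitrarily large, $b_f/U_n$ is uniformly integrable. Its limit vanishes off arcs, by Proposition \ref{prop:thin}. So \eqref{eq:dict1} gives $\EE[b\mid\xi]=\Gamma_Df(\xi)$. Next, by \eqref{eq:newton} and \eqref{eq:dict2},
\[
\EE\Big(\frac1{|\Lambda_K|}\sum_{y\in\Lambda_K}b(y)\wedge\lambda\Big)^2\leq\EE\big(\Gamma_Df(\xi)\big)^2+\lambda^2\lim_ng_n(K).
\]
By Jensen's inequality the left side is at least $\EE(\EE[b\wedge\lambda\mid\cI])^2$. Let $K\to\infty$ and then $\lambda\to\infty$. We find that $\EE[b\mid\cI]$ has no larger second moment than its own conditional expectation given $\xi$. Hence
\begin{equation}\label{eq:selfav}
\EE[b\mid\cI]=\Gamma_Df(\xi).
\end{equation}
In the same way \eqref{eq:var} gives $\EE[\one_\arc\mid\cI]=m$. Proposition \ref{prop:markov} thus applies to the future observable $b-\one_\arc\Gamma_Df(\xi)/m$.

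Parametrise each arc by the time $t$ which it has spent over $D_n$, in units of $U_n$. For a bounded continuous $f'\geq0$ and $s>0$, define the bounded past observable
\[
a_{f'}(t)=s\int_0^te^{-s(t-t')}f'(t')\,dt'.
\]
By Fubini's theorem, $\int f'b\,dt=\int a_{f'}(f/s+b)\,dt$ on each arc. Take expectations and use Proposition \ref{prop:markov} to obtain
\begin{equation}\label{eq:res}
(f',\Gamma_Df)=\EE\big[a_{f'}\big(f(\xi)/s+\Gamma_Df(\xi)/m\big)\big].
\end{equation}
The form $(f',f'')\mapsto m^{-1}\EE[a_{f'}f''(\xi)]$ is given by a positive measure on $D\times D$. Both marginals are bounded by the normalised Lebesgue measure, because $a_1\leq\one_\arc$ and $\int a_{f'}\,dt\leq\int f'\,dt$. The form therefore equals $(f',\Pi f'')$ for a positivity-preserving contraction $\Pi$ with $\Pi1\leq1$. For $s=m/\kappa$, the identity \eqref{eq:res} says that $\Gamma_D=\Pi(\kappa+\Gamma_D)$.
\end{proof}

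We can now finish the proof of Theorem \ref{thm:equiv}. The vectors $\nabla(\Gamma*f)(0)$, for real $f\in C_c^\infty(\RR^d)$, span $\RR^d$. Otherwise $\Gamma$ would be invariant along some line, and stretching an ellipsoid along that line would contradict \eqref{eq:Gamma}, since $\theta<1$. Choose $f_1,\dotsc,f_d$ so that $u=(\Gamma*f_1,\dotsc,\Gamma*f_d)$ is a bi-Lipschitz diffeomorphism on a small ball $D_0$ about the origin. Let $D$ contain $D_0$ and the supports of the $f_i$.

By Lemma \ref{lem:resolvent}, the form $\cE(f)=(f,(\kappa+\Gamma_D)^{-1}f)$ satisfies
\[
\kappa\,\cE(f)=(f,(1-\Pi)f)=\frac12\iint|f(\xi)-f(\xi')|^2\,\Pi(d\xi,d\xi')+\big(1-\Pi1,|f|^2\big),
\]
where $\Pi(d\xi,d\xi')$ is the positive measure representing $\Pi$. Consequently, for $k\in\RR^d$,
\[
\cE(e^{ik\cdot u}-1)\leq|k|^2\sum_i\cE(\Gamma_Df_i)\leq|k|^2\sum_i(f_i,\Gamma_Df_i)=C|k|^2,
\]
uniformly in $\kappa$. Let $e_k=\one_{D_0}e^{ik\cdot u}$. By the Riemann--Lebesgue lemma, $(e_k,e^{ik\cdot u}-1)$ has a positive limit as $|k|\to\infty$. By the Cauchy--Schwarz inequality,
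\[
|(e_k,e^{ik\cdot u}-1)|^2\leq\big(e_k,(\kappa+\Gamma_D)e_k\big)\,\cE(e^{ik\cdot u}-1).
\]
Letting $\kappa\to0$, we get $(e_k,\Gamma_De_k)\geq c|k|^{-2}$ for all large $k$. Average over a centred Gaussian vector $k$ whose coordinates are independent with variance $R^2$. Since $u$ is bi-Lipschitz on $D_0$, \eqref{eq:Gamma} gives
\[
cR^{-2}\leq C\int e^{-cR^2|\xi|^2}\,\Gamma(d\xi)\leq CR^{-d\theta}
\]
for all large $R$. This is impossible because $d\theta>2$. \qed

\section{Order and continuity}

Both Theorem \ref{thm:ferri} and Theorem \ref{thm:cont} rest on the following consequence of Theorem \ref{thm:equiv}.

\begin{lemma}\label{lem:gap}
Fix $(\beta,J)$ with $\beta\leq\infty$, and $m_0>0$. Let $\Delta$ be a function of the parameters such that an admissible sequence with $(\beta_n,J_n)\to(\beta,J)$ is thin if and only if $\Delta_n\to0$. Then for all sufficiently small $\delta>0$, there is no such admissible sequence with $\Delta_n=\delta$ and $m_n\geq m_0$ for all $n$.
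\end{lemma}

\begin{proof}
Suppose that there are such sequences for $\delta=\delta_k\downarrow0$. None of them is thin, so $I_n\to\infty$ along each. From the $k$-th sequence choose a term with $I\geq k$ and $h\leq1/k$, whose temperature and couplings are within $1/k$ of their limits. These terms form an admissible sequence with $\Delta\to0$. It is therefore thin, although $I\to\infty$.
\end{proof}

\subsection{Ferrimagnets: proof of Theorem \ref{thm:ferri}}

Let $\rho>\frac12$ and $\Delta=2\rho-1-M$. By \eqref{eq:dict1}, for $x$ uniform in $X$,
\begin{equation}\label{eq:Delta}
\Delta=\EE[\eps_x;\ x\text{ is on a free loop}],\qquad m\geq M .
\end{equation}

\begin{lemma}\label{lem:velocity}
An admissible sequence with $\beta_n\to\infty$ has $\lim_n\Delta_n\geq0$, with equality if and only if it is thin.
\end{lemma}

\begin{proof}
The average $\bar\eps$ is the velocity of a thread in the time direction. By Lemma \ref{lem:common}, all long threads meeting the slice have the same velocity $V$, which is $\cI$-measurable. Put $V=0$ if there are none. As $\beta_n\to\infty$, a short thread does not wind around the time circle, so it crosses the slice equally often in the two directions. Averaging over the crossings gives $\EE[\eps\one_{\rm short}\mid\cI]=0$, whereas $\EE[\eps\mid\cI]=2\rho-1$. For the event $\mathcal A=\{V<2\rho-1\}$ it follows that
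\[
(2\rho-1)\PP(\mathcal A)=\EE[\eps\one_{\rm long}\one_{\mathcal A}]=\EE[V\one_{\rm long}\one_{\mathcal A}].
\]
This forces $\PP(\mathcal A)=0$. By \eqref{eq:Delta},
\[
\lim_n\Delta_n=\EE[V;\ x\text{ is on a long thread of a free loop}].
\]
This is non-negative, and vanishes exactly when there are almost surely no such threads. By Proposition \ref{prop:thin}, that is the case for a thin sequence.

Conversely, suppose that free loops have no long threads. If two threads of one arc met the slice, then an empty window meeting both would cut out a piece of unbounded length with both ends at the window. Rewiring would close it into a free loop with a long thread. So each strand meets the slice in at most one thread. Each thread meets the slice finitely often, since it is short or has positive velocity. By \eqref{eq:dict2} and bounded convergence, the sequence is thin.
\end{proof}

Since $m\geq M$, it suffices to prove the assertion about $M_0$ in Theorem \ref{thm:ferri}. Suppose that it fails for some $\delta_0>0$. Then there are $\beta_n\to\infty$, $h_n'\leq\beta_n^{-1/2}$ and $L_n\geq(h'_n)^{-d}$ at which $|\Delta|>\delta_0$. A subsequence with $\Delta<-\delta_0$ would be admissible, contrary to Lemma \ref{lem:velocity}, so we may assume that $\Delta>\delta_0$.

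Only winding loops contribute to \eqref{eq:Delta}. They have length at least $\beta$, and given the links each is free with probability at most $2e^{-\beta h}$. So $\Delta\to0$ at the fields $h=\beta_n^{-1/2}$. Since $\Delta$ is continuous in $h$, for each $\delta<\min(\delta_0,\rho-\frac12)$ and all large $n$ there is $h_n\in[h_n',\beta_n^{-1/2}]$ at which $\Delta=\delta$. There $m\geq\rho-\frac12$, so these parameters form an admissible sequence. This contradicts Lemmas \ref{lem:gap} and \ref{lem:velocity}. \qed

\subsection{The ordered phase: proofs of Theorems \ref{thm:IR} and \ref{thm:cont}}

The function $(\beta L^d)^{-1}\log\operatorname{tr}e^{-\beta H}$ is convex in $h$, with derivative $qm/2$. It is Lipschitz in $1/\beta$ and $J$, and it is within $C/L$ of its limit as $L\to\infty$. By the variational principle, that limit increases by at least $qhm^\star/2$ when the field goes from $0$ to $h$. For $(\beta',J')$ near $(\beta,J)$ we therefore have
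\begin{equation}\label{eq:convex}
m(\beta',J',h,L)\geq m^\star(\beta,J)-\frac Ch\Big(\frac1L+\Big|\frac1{\beta'}-\frac1\beta\Big|+|J'-J|\Big).
\end{equation}
Along an admissible sequence with $(\beta_n,J_n)\to(\beta,J)$, the Gibbs states converge to an equilibrium state $\psi$. By \eqref{eq:var},
\begin{equation}\label{eq:crit}
\lim_nm_n\leq\ell(\psi),\quad\text{with equality if and only if the sequence is thin.}
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:IR}]
We may assume that $p<d$, and we take $\theta=p/d$. By \eqref{eq:FB} it suffices to bound $I$ for small $h$ and $L\geq h^{-d}$. If this were impossible, there would be $h_n\to0$ and $L_n\geq h_n^{-d}$ with $I_n\to\infty$. By \eqref{eq:convex}, $\lim_nm_n\geq m^\star\geq\ell(\psi)$. So the sequence is admissible, and it is thin by \eqref{eq:crit}. This contradicts Theorem \ref{thm:equiv}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cont}]
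Write $m^\star=m^\star(\beta,J)$. A state attaining this maximum has $\ell=m^\star$, so by hypothesis all equilibrium states do. By \eqref{eq:crit}, the function $\Delta=m^\star-m$ satisfies the assumption of Lemma \ref{lem:gap}.

Limits of equilibrium states are equilibrium states, so the spontaneous magnetisation is upper semicontinuous. If it is not continuous at $(\beta,J)$, there are $\delta_0>0$ and $(\beta_n,J_n)\to(\beta,J)$ with $m^\star(\beta_n,J_n)<m^\star-\delta_0$. By upper semicontinuity we may take the $\beta_n$ finite. Choose $h_n'\to0$ and $L_n\geq(h_n')^{-d}$ at which $\Delta>\delta_0$. By \eqref{eq:convex}, there are $h_n''\geq h'_n$ tending to zero along which $\limsup\Delta\leq0$. So for each $\delta<\delta_0/2$ and all large $n$, there is $h_n\in[h_n',h_n'']$ at which $\Delta=\delta$. There $m\geq m^\star/2>0$, and this contradicts Lemma \ref{lem:gap}.
\end{proof}

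\appendix

\section{Stability: proof of Lemma \ref{lem:stable}}\label{app:stable}

Call a polynomial \emph{stable} if it has no zeros when all its variables have positive real part. Replace the Poisson processes by independent trials at distinct times, on a mesh of width $\tau$. We obtain a finite directed network whose nodes are the possible links, the possible pins, the seams of the sites, and the points of $\Lambda$. Colour its edges with $0$ and $1$. At each node, give each incoming edge a variable $z$ and each outgoing edge a variable $w$. We record the weights of the node in a polynomial, in which a colouring is represented by the product of the factors $z^{1-\text{colour}}$ and $w^{\text{colour}}$. Thus $z+w$ transmits the colour unchanged.

We assign the polynomials
\begin{align*}
&(z_1+w_1)(z_2+w_2)+\lambda(z_1+w_2)(z_2+w_1)&&\text{to a possible link, with }\lambda=J\tau,\\
&z+w+h\tau\big(z+b_1f_1(y)+b_2f_2(y)\big)&&\text{to a possible pin at }y,\\
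&z+w+a|\Lambda|^{-1}zw&&\text{to a point of }\Lambda .
\end{align*}
Here $a,b_1,b_2$ are further variables. The second polynomial is clearly stable, and so is the third, after division by $zw$. The first is a quadratic form with non-negative coefficients and eigenvalues $1+\lambda$, $0$, $-\lambda$, $-1$. If it vanished at $s+it$, with all entries of $s$ positive, then $s$ and $t$ would be orthogonal for the form and would both have positive square. This is impossible with only one positive eigenvalue.

To join an outgoing edge to an incoming one, we set their variables equal and take the coefficient of the first power. By the theorems of Gauss--Lucas and Hurwitz, the result is stable or zero. The uniform average over permutations at a seam is a limit of compositions of normalised link nodes with $\lambda=1$, so it is stable too. Joining all edges therefore gives a polynomial in $a,b_1,b_2$ which is stable or zero.

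We now expand this polynomial. We choose links and permutations, and thereby loops. Along the loops we choose ordinary pins, where the colour is $0$ on both sides; marked pins, where it changes from $1$ to $0$; and marked points of $\Lambda$, where it changes from $0$ to $1$. A free loop can contain no marked point and has two colourings. An arc has either no marked point and an ordinary final pin, or exactly one marked point and a marked final pin. After normalisation, the polynomial is thus the discrete version of $P(ab_1,ab_2)$.

Let $\tau\to0$. Since $P(0,0)=1$, Hurwitz's theorem shows that $P(ab_1,ab_2)$ is stable. Any two numbers in the upper half-plane can be written as $ab_1$ and $ab_2$ with all three factors in the right half-plane, by taking the argument of $a$ close to $\pi/2$. \qed

\end{document}
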